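# Chaotic traveling waves on a falling viscous film

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional traveling waves on a liquid layer running down an inclined plane. The flow obeys the full free-boundary Navier–Stokes equations with no slip at the wall, and gravity is the only external force. We write the problem as an evolution equation in the streamwise coordinate, in a form that remains regular at infinite surface tension. In this limit a $0^3$ resonance occurs for every Reynolds number and every inclination, and a center manifold reduction leads to a third-order ordinary differential equation. For every Reynolds number above the Benjamin–Yih critical value and all sufficiently strong surface tension, we prove that there are chaotic traveling waves. The distances between their humps follow a prescribed bi-infinite sequence, and for an open set of speeds the waves form a set of positive topological entropy. Below the critical value, every small wave in the same regime is a uniform film or a bore.

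## 1 Introduction

### 1.1 Falling films

A viscous liquid flows down a plane inclined at an angle $\theta\in(0,\pi)$ to the horizontal. For $\theta>\pi/2$ it hangs beneath the plane. The coordinate $x$ points down the plane, and the liquid occupies $0<y<h(x)=1+\eta(x)$.

Lengths and velocities are measured in units of the thickness and surface speed of the flat film. We denote by $R\ge0$ the Reynolds number based on these scales. The parameter $S>0$ is the coefficient of surface tension divided by the product of the dynamic viscosity and the surface speed. Put $\gamma=\cot\theta$ and write the pressure as $p+2\gamma(1-y)$. A wave traveling with speed $c$ satisfies

$$R\big((u-c)u_x+vu_y\big)=-p_x+\Delta u+2,\tag{1.1}$$
$$R\big((u-c)v_x+vv_y\big)=-p_y+\Delta v,\tag{1.2}$$
$$u_x+v_y=0\tag{1.3}$$

in the liquid, together with

$$u=v=0\quad\text{on }y=0,\tag{1.4}$$
$$(-p+2\gamma\eta)\mathbf n+(\nabla\mathbf u+\nabla\mathbf u^{T})\mathbf n=S\kappa\,\mathbf n\quad\text{on }y=h,\tag{1.5}$$
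$$\int_0^{h(x)}(u-c)\,dy=\tfrac23-c.\tag{1.6}$$

Here $\mathbf u=(u,v)$, $\mathbf n$ is the outer unit normal and $\kappa=\eta''/(1+\eta'^2)^{3/2}$. Equation (1.6) is the integrated form of the kinematic condition $v=(u-c)\eta'$. Its constant is that of the flat film

$$\eta=0,\qquad u=U(y):=2y-y^2,\qquad v=p=0 .$$

A *traveling wave* is a classical solution of (1.1)–(1.6).

Benjamin [3] and Yih [25] found that the flat film is unstable to long waves when $R$ exceeds $R_c=\frac54\cot\theta$. We set

$$b=\tfrac85R-2\gamma=\tfrac85(R-R_c).$$

Experiments going back to Kapitza and Kapitza [11] show that unstable films develop trains of humps, and without periodic forcing these are irregularly spaced [6]. We ask whether the Navier–Stokes problem (1.1)–(1.6) has chaotic solutions of this form.

### 1.2 Previous work on model equations

The theory of irregular film waves rests on long-wave models such as that of Benney [4]. For strong surface tension, formal expansions lead to the Kuramoto–Sivashinsky equation [17, 22]. After scaling, its traveling waves solve the equation studied by Michelson [15],

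$$Q'''+\lambda Q'=1-Q^2 .\tag{1.7}$$

Pumir, Manneville and Pomeau [20] computed waves with several humps for a long-wave model. Further numerical and formal work is reviewed in [6].

Much is known rigorously about (1.7). Kuramoto and Tsuzuki [13] found an explicit heteroclinic orbit. Ibáñez and Rodríguez [8] proved that it forms a cycle with a topologically transverse return orbit, and deduced that generic unfoldings of a triple zero eigenvalue contain Shilnikov loops; see also [2]. Wilczak [24] gave a computer-assisted proof that (1.7) itself has such loops. These results do not say whether the dynamics of (1.7) occur in (1.1)–(1.6).

### 1.3 Previous work on the Navier–Stokes equations

Leoni and Tice [14] constructed viscous traveling waves generated by an applied moving force or stress. For flow driven by gravity alone, Nishida, Teramoto and Yoshihara [19] studied the Hopf bifurcation of periodic waves, and Abraham and Wheeler [1] treated roll waves by global bifurcation. Stevenson and Tice [23] constructed bores in a shallow layer with a Navier slip condition. Temporal chaos has recently been established for the Navier–Stokes equations on a torus with a suitably chosen body force [27]. To our knowledge, the existence of chaotic waves for the film problem has remained open.

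Our method comes from the inviscid theory. Spatial dynamics is due to Kirchgässner [12], and was applied to viscous flow in fixed domains in [9]. We follow the scheme used by Nilsson [18] for internal waves, which builds on Buffoni, Groves and Toland [5]. One treats $x$ as time, linearizes the boundary conditions by a change of variables, and reduces to a center manifold at a parameter value where zero is a highly degenerate eigenvalue. A robust homoclinic orbit of the limiting equation then generates infinitely many waves.

In [5, 18] the last step uses the Hamiltonian structure. Our problem is neither Hamiltonian nor reversible, and we use the mechanism of Shilnikov [21] instead.

### 1.4 Outline of this paper

In Section 2 we write (1.1)–(1.6) as an evolution equation. One of the unknowns is the mean pressure divided by $S$, which makes $1/S$ a regular parameter. At $1/S=0$ and $c=2$ the only imaginary eigenvalue is zero, with a Jordan block of size three. This holds for all $R$ and $\theta$.

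Section 3 contains the reduction and the main results. For $R>R_c$ and small $\varepsilon=\pm S^{-1/2}$, Theorem 5 gives waves of the form

$$\eta(x)\approx\varepsilon\sum_{j\in\mathbb Z}\Phi(\varepsilon x-X_j),$$

where $\Phi$ is a fixed pulse and the gaps $X_{j+1}-X_j$ are prescribed up to a bounded error. It also gives positive topological entropy and infinitely many waves with any finite number $n\ge2$ of humps. Theorem 7 shows that none of this occurs among small waves when $R<R_c$. We do not estimate how large $S$ must be, and we make no claim about stability.

The appendices prove, without computer assistance, the property of (1.7) that we need.

## 2 Spatial dynamics formulation of the film problem

Let $z=y/h(x)$, $s=\eta'$, $\sigma=1/S$ and $\delta=c-2$, and write $\mu=(\delta,\sigma)$. We regard all fields as functions of $(x,z)$ and introduce

$$\zeta=h(u_y-v_x),\qquad \tilde p=p-\int_0^1p\,dz,\qquad q=-\sigma\int_0^1p\,dz,$$

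where the derivatives in $\zeta$ are taken in the original variables. The tilde is omitted below. Integrals without limits in this section are over $0<z<1$.

By (1.6) and the kinematic condition,

$$h=\frac{c-\frac23}{c-\int u},\qquad s=\frac{v(1)}{u(1)-c}.\tag{2.1}$$

We use (2.1) to define $h$, $\eta=h-1$ and $s$ as functions of the state $w=(u,v,\zeta,p,q)$.

A dot denotes the $x$-derivative at fixed $z$. Since $\Delta u=(u_y-v_x)_y$ and $\Delta v=-(u_y-v_x)_x$, equations (1.1)–(1.3) become

$$\dot u=(zs\,u_z-v_z)/h,\tag{2.2}$$
$$\dot v=(zs\,v_z+u_z-\zeta)/h,\tag{2.3}$$
$$\dot\zeta=s(z\zeta)_z/h-p_z-R\big[(u-c)(u_z-\zeta)+vv_z\big],\tag{2.4}$$
$$\dot p=G-\int G,\qquad \dot q=-\sigma\int G,\tag{2.5}$$

where

$$G=\frac{zs\,p_z}{h}+\frac{\zeta_z}{h^2}+2+\frac Rh\big[(u-c)v_z-vu_z\big].$$

Conversely, integrating (2.2) gives $\int\dot u=s(c-\int u)/h$. Hence $\dot h=s$ follows from (2.1) and (2.2).

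The tangential part of (1.5) says that

$$B_1:=(1-s^2)(2u_z-\zeta)+4sv_z$$

vanishes at $z=1$. The normal part says that

$$\kappa=q+\sigma N(1),\qquad N:=-p+2\gamma\eta+\frac{2(1-s^2)v_z-2s(2u_z-\zeta)}{h(1+s^2)}.\tag{2.6}$$

Differentiating $s$ in (2.1), and using (2.2), (2.3) and $B_1(1)=0$, we find

$$\dot s=\frac{(1-s^2)u_z+2sv_z-\zeta}{h(u-c)}\bigg|_{z=1}=-\frac{(1+s^2)\zeta(1)}{2h(u(1)-c)} .$$

Thus (2.6) is equivalent to the vanishing at $z=1$ of

$$B_2:=\zeta+2h(u(1)-c)\sqrt{1+s^2}\,(q+\sigma N).$$

With $B=(B_1,B_2)$, the conditions at the surface are

$$B(w,\mu)\big|_{z=1}=0.\tag{2.7}$$

We work in the Hilbert spaces

$$\mathcal X=\Big\{w\in H^1\times H^1\times L^2\times L^2\times\mathbb R:\ u(0)=v(0)=0,\ \int p=0\Big\},$$
$$\mathcal Z=\big\{w\in\mathcal X\cap(H^2\times H^2\times H^1\times H^1\times\mathbb R):\ v_z(0)=0,\ \zeta(0)=u_z(0)\big\}.$$

The flat film $w_*=(U,0,U',0,0)$ is an equilibrium for every $\mu$. The right-hand side $V(w,\mu)$ of (2.2)–(2.5) is analytic from a neighborhood of $(w_*,0)$ in $\mathcal Z\times\mathbb R^2$ into $\mathcal X$.

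For $\sigma>0$, a solution $w\in C^3(\mathbb R;\mathcal Z)$ of (2.2)–(2.5), (2.7) near $w_*$ gives a traveling wave. To check its regularity, solve (2.4), (2.5) for $(\zeta_z,p_z)$ and (2.2), (2.3) for $(u_z,v_z)$. Both determinants are positive multiples of $1+z^2s^2$. It follows that $\zeta,p\in C^2(\mathbb R;H^2)$ and then $u,v\in C^2(\mathbb R;H^3)$, so the solution is classical.

The linearization at $(w_*,0)$ is

$$Lw=\begin{pmatrix}zU's-v_z\\ u_z-\zeta\\ s(zU')'-p_z-R(U-2)(u_z-\zeta)\\ G_1-\int G_1\\ 0\end{pmatrix},\qquad G_1=\zeta_z+4\eta+R\big[(U-2)v_z-U'v\big],$$

with domain

$$\mathcal D(L)=\{w\in\mathcal Z:\ u_z(1)=q,\ \zeta(1)=2q\}.$$

Here and in Section 2.1, $\eta=\frac34\int u$ and $s=-v(1)$ are the linearizations of (2.1).

### 2.1 Spectrum of $L$

**Lemma 1.** *For real $k$ of sufficiently large modulus, $L-ik:\mathcal D(L)\to\mathcal X$ is bijective and*

$$|k|\,\|w\|_{\mathcal X}+\|w\|_{\mathcal Z}\le C\|(L-ik)w\|_{\mathcal X}.$$

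*Proof.* The operator $L$ differs from

$$L_0w=\Big(-v_z,\ u_z-\zeta,\ -p_z,\ \zeta_z-\int\zeta_z,\ 0\Big)$$

by a bounded operator on $\mathcal X$. By a Neumann series it suffices to treat $(L_0-ik)w=f$.

The last component gives $q=if_5/k$. Both sides of the first two components vanish at $z=0$, so these equations are equivalent to their $z$-derivatives. Set

$$Y=\Big(u_z,\ v_z,\ \zeta,\ p+(ik)^{-1}\int\zeta_z\Big).$$

The problem is then equivalent to

$$Y_z=kMY+g,\qquad MY=i(Y_2+Y_4,\,-Y_1,\,Y_4,\,-Y_3),$$

with $g=(f_2'+f_4,-f_1',f_4,-f_3)$ and the boundary conditions

$$(Y_2,\,Y_1-Y_3)(0)=(0,0),\qquad (Y_1,Y_3)(1)=(q,2q).$$

The eigenvalues of $M$ are $\pm1$, with generalized eigenspaces

$$\mathcal E_\pm=\big\{(\pm i\alpha_2+\tfrac12\alpha_1,\ \alpha_2,\ \alpha_1,\ \mp i\alpha_1):\ \alpha_1,\alpha_2\in\mathbb C\big\}.$$

Each of the maps $Y\mapsto(Y_2,Y_1-Y_3)$ and $Y\mapsto(Y_1,Y_3)$ is a bijection from each of $\mathcal E_\pm$ onto $\mathbb C^2$.

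Extend $g$ by zero to $\mathbb R$. By homogeneity, $|(i\xi-kM)^{-1}|\le C/(|\xi|+|k|)$. The Fourier transform therefore gives a particular solution $Y^p$ with

$$|k|\|Y^p\|_{L^2}+\|Y^p_z\|_{L^2}\le C\|f\|_{\mathcal X},\qquad\text{and hence}\qquad \sup|Y^p|\le C|k|^{-1/2}\|f\|_{\mathcal X}.$$

The general solution is

$$Y=Y^p+e^{kMz}Y^0+e^{kM(z-1)}Y^1,\qquad Y^0\in\mathcal E_{-\operatorname{sgn}k},\quad Y^1\in\mathcal E_{\operatorname{sgn}k}.$$

The boundary conditions form a linear system for $(Y^0,Y^1)$ whose matrix is exponentially close to a fixed invertible one. It has a unique solution, and $|Y^0|+|Y^1|\le C|k|^{-1/2}\|f\|_{\mathcal X}$. The two exponentials have $L^2$ norms $O(|k|^{-1/2})$ on the respective subspaces. Thus $|k|\|Y\|_{L^2}+\|Y_z\|_{L^2}\le C\|f\|_{\mathcal X}$, which is the required estimate. ∎

By Lemma 1, $L$ is closed, its graph norm is equivalent to the norm of $\mathcal Z$, and its resolvent is compact. It has finitely many imaginary eigenvalues, each of finite multiplicity. Let $\mathcal X_1$ be their spectral subspace and $\mathcal X_2$ the complementary spectral subspace.

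**Lemma 2.** *For every $R\ge0$, the map $\Lambda w=(\eta,s,q)$ is an isomorphism from $\mathcal X_1$ onto $\mathbb R^3$. In these coordinates $L$ acts as $(\eta,s,q)\mapsto(s,q,0)$.*

*Proof.* Using $\int zU'=\frac13$ and the boundary conditions, we obtain $\Lambda Lw=(s,q,0)$ for all $w\in\mathcal D(L)$. Hence $\Lambda L^3=0$. Since $L$ is invertible on $\mathcal X_2$, the map $\Lambda$ vanishes there. It maps $\mathcal X$ onto $\mathbb R^3$, so it maps $\mathcal X_1$ onto $\mathbb R^3$.

The kernel of $\Lambda$ in $\mathcal X_1$ is invariant under $L$. If it is nontrivial, its complexification contains an eigenvector with eigenvalue $ik$, $k\in\mathbb R$, and $\eta=s=q=0$. Put $\phi(z)=\int_0^zu$. Then $v=-ik\phi$ and $\zeta=\phi''-k^2\phi$. Eliminating $p$ gives the Orr–Sommerfeld problem

$$(\partial_z^2-k^2)^2\phi=ikR\big[(U-2)(\phi''-k^2\phi)+2\phi\big],\qquad \phi(0)=\phi'(0)=\phi(1)=\phi''(1)=0 .$$

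As in the classical bounds on the wave speed [10], multiply by $\bar\phi$ and integrate. The left side gives the real number

$$\int|\phi''|^2+2k^2|\phi'|^2+k^4|\phi|^2,$$

so $\phi=0$ if $kR=0$. The imaginary part of the right side is

$$kR\int\Big[(2-U)\big(|\phi'|^2+k^2|\phi|^2\big)+|\phi|^2\Big],$$

so $\phi=0$ also if $kR\ne0$. Then $p_z=0$ and $w=0$, a contradiction. ∎

The vectors in $\mathcal X_1$ with coordinates $(1,0,0)$ and $(0,1,0)$ are

$$e_1=(2U,0,2U',0,0),\qquad e_2=(R\psi',\,-z^2,\,R\psi'',\,1-2z,\,0),\tag{2.8}$$

where $\psi=z^2(z-1)(z-2)^2/30$. Indeed, $\psi''(1)=0$ and $\psi'''=2z^2-4z+\frac85$, and substitution gives

$$Le_1=0,\qquad Le_2=e_1,\qquad G_1(e_2)=\tfrac85R.\tag{2.9}$$

### 2.2 Linearizing the boundary conditions

We remove the nonlinearity in (2.7) by a version of the device used in [5, 18]. Near $(w_*,0)$ the map $B$ is analytic both from $\mathcal X\times\mathbb R^2$ to $(L^2)^2$ and from $\mathcal Z\times\mathbb R^2$ to $(H^1)^2$. Its derivative with respect to $w$ at that point is $B^0w=(2u_z-\zeta,\ \zeta-2q)$. Define

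$$J(f_1,f_2)=\Big(\tfrac12\int_0^zt\,(f_1+f_2)(t)\,dt,\ 0,\ zf_2,\ 0,\ 0\Big).$$

This operator is bounded from $(L^2)^2$ to $\mathcal X$ and from $(H^1)^2$ to $\mathcal Z$, and $B^0Jf=zf$. Set

$$\hat w=\mathcal G(w,\mu):=w-w_*+J\big[B(w,\mu)-B(w_*,\mu)-B^0(w-w_*)\big].$$

Then $\mathcal G(w_*,\mu)=0$ and $d_w\mathcal G[w_*,0]=I$. Thus $\mathcal G(\cdot,\mu)$ is a local analytic diffeomorphism of both $\mathcal X$ and $\mathcal Z$. Moreover, $B^0\hat w$ and $B(w,\mu)$ agree at $z=1$, so (2.7) holds exactly when $\hat w\in\mathcal D(L)$.

The transformed vector field $d_w\mathcal G[w,\mu]V(w,\mu)$ gives the equation

$$\dot{\hat w}=L\hat w+\mathcal F(\hat w,\mu).\tag{2.10}$$

Here $\mathcal F$ is analytic from a neighborhood of the origin in $\mathcal D(L)\times\mathbb R^2$ to $\mathcal X$, with $\mathcal F(0,\mu)=0$ and $d_{\hat w}\mathcal F[0,0]=0$.

## 3 Center manifold reduction

We use the following theorem of Mielke [16]; see also [18, Section 3].

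**Theorem 3.** *Let $L$ be a closed operator on a Hilbert space $\mathcal X=\mathcal X_1\oplus\mathcal X_2$, where both summands are closed and invariant. Assume that:*

- *$\mathcal X_1$ is finite-dimensional and $L|_{\mathcal X_1}$ has imaginary spectrum;*
- *$\|(L|_{\mathcal X_2}-ik)^{-1}\|\le C/(1+|k|)$ for all real $k$;*
- *$\mathcal F$ is analytic from a neighborhood of the origin in $\mathcal D(L)\times\mathbb R^2$ to $\mathcal X$, with $\mathcal F(0,0)=0$ and $d_{\hat w}\mathcal F[0,0]=0$.*

*Then for every $n$ there is a $C^n$ map $\Psi$ from a neighborhood of the origin in $\mathcal X_1\times\mathbb R^2$ to $\mathcal X_2\cap\mathcal D(L)$, with $\Psi(0,0)=0$ and $d_1\Psi[0,0]=0$, having the following properties for small $\mu$. Every solution of (2.10) on $\mathbb R$ which stays in a certain fixed neighborhood of the origin in $\mathcal D(L)$ lies on the graph of $\Psi(\cdot,\mu)$. Every small solution of the equation obtained by restricting (2.10) to this graph and projecting onto $\mathcal X_1$ lifts to a solution of (2.10).*

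Section 2 verifies all three hypotheses. We take $n=8$ and transfer the manifold to the variable $w$ by $\mathcal G^{-1}$.

### 3.1 The $0^3$ resonance

The quantities $\eta$, $s$ and $\kappa$, defined by (2.1) and (2.6), are analytic functions of $(w,\mu)\in\mathcal Z\times\mathbb R^2$. Their derivative with respect to $w$ at $(w_*,0)$ is $\Lambda$. By Lemma 2 they are coordinates on the center manifold.

**Lemma 4.** *The reduced system has the form*

$$\eta'=s,\qquad s'=\kappa(1+s^2)^{3/2},\qquad \kappa'=\sigma F(\eta,s,\kappa,\delta,\sigma),\tag{3.1}$$

*where $F$ is of class $C^7$, $F(0,0,0,\delta,\sigma)=0$ and*

$$F(\eta,0,0,\delta,0)=\frac{3\delta\eta-6\eta^2-2\eta^3}{(1+\eta)^3},\qquad \partial_sF(0)=-b.\tag{3.2}$$

*Proof.* The first two equations were derived in Section 2. On the center manifold, $\dot w$ is a $C^7$ function of the coordinates and parameters with values in $\mathcal Z$. By (2.5) and (2.6), the third equation holds with

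$$F=-\int_0^1G\,dz+d_w\big(N|_{z=1}\big)\,\dot w .$$

The equilibrium $w_*$ lies on the manifold for every small $\mu$, and $F$ vanishes there.

For $\sigma=0$ and $A$ near $1$, the state $(AU,0,AU',0,0)$ satisfies (2.7). It is an equilibrium, because $G=2-2A/h^2$ does not depend on $z$. It therefore lies on the center manifold, with $s=\kappa=0$. From (2.1) we get $2A=(2+3c\eta)/h$. Hence $F=-G=(2+3c\eta)/h^3-2$, which is the first formula in (3.2).

The tangent vector in the $s$-direction at the origin is $e_2$. By (2.8) and (2.9),

$$\partial_sF(0)=-\int_0^1G_1(e_2)\,dz+d_w\big(N|_{z=1}\big)e_1=-\tfrac85R+2\gamma.\qquad∎$$

### 3.2 Supercritical Reynolds numbers

**Theorem 5.** *Let $\theta\in(0,\pi)$ and $R\ge0$ satisfy $R>R_c$. There exist $c_*>0$, $C_0>0$ and a nonzero, exponentially decaying solution $\Phi$ of*

$$\Phi'''+b\Phi'=3c_*\Phi-6\Phi^2\tag{3.3}$$

*with the following property. For each $\vartheta>0$ there are $S_0,\ell_0>0$ such that, for every $S\ge S_0$ and either choice of $\varepsilon=\pm S^{-1/2}$, there is a speed $c_\varepsilon$ with $|c_\varepsilon-2-\varepsilon c_*|\le\vartheta|\varepsilon|$ for which the statements below hold.*

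1. *Let $(\ell_j)_{j\in\mathbb Z}$ be any sequence with $\ell_j\ge\ell_0$ and $\ell_{j+1}\ge\frac23\ell_j$. There are a traveling wave of speed $c_\varepsilon$ and points $X_j$ such that $|X_{j+1}-X_j-\ell_j|\le C_0$ for all $j$ and*
$$\sup_{x\in\mathbb R}\Big|\eta(x)-\varepsilon\sum_j\Phi(\varepsilon x-X_j)\Big|\le\vartheta|\varepsilon|.\tag{3.4}$$
*If the sequence is periodic, the wave can be chosen periodic.*

2. *For every $\bar\ell<\infty$ there is an open interval of speeds around $c_\varepsilon$ on which statement 1 holds for all such sequences with $\sup_j\ell_j\le\bar\ell$.*

3. *For every $n\ge2$ and all $c$ in an open interval around $c_\varepsilon$, there is a translation-invariant set of wave profiles of speed $c$, compact in $C^2_{\rm loc}(\mathbb R)$, on which translation has positive topological entropy. This flow has a cross-section whose return map has the full shift on $n$ symbols as a factor.*

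4. *For every $n\ge2$ there are infinitely many speeds, converging to $c_\varepsilon$, at which there is an exponentially localized wave satisfying (3.4) with a sum of exactly $n$ widely separated pulses.*

The time evolution of a traveling wave is a translation. Statement 3 thus also says that the thickness $1+\eta(x_0-ct)$, recorded at a fixed point $x_0$ of the plane, is a chaotic function of time.

Equation (1.7) has the equilibria $E_\pm=(\pm1,0,0)$ in $(Q,Q',Q'')$-space. For $\lambda>0$, let $r>0$ solve $r^3+\lambda r=2$, and put $\omega^2=\lambda+\frac34r^2$. The eigenvalues at $E_-$ are $r$ and $-r/2\pm i\omega$. Those at $E_+$ are their negatives. The following result is proved in the appendices.

**Proposition 6.** *There is $\lambda_*>0$ at which (1.7) has a solution $Q_*$ homoclinic to $E_-$, with the following property. For $\lambda\neq\lambda_*$ near $\lambda_*$, the corresponding branch of the unstable manifold misses the local stable manifold on its return. It passes on opposite sides for $\lambda<\lambda_*$ and $\lambda>\lambda_*$.*

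*Proof of Theorem 5.*

**Step 1: scaling.** For $\lambda$ near $\lambda_*$ set

$$\sigma=\varepsilon^2,\qquad k=\varepsilon\sqrt{b/\lambda},\qquad \delta=\tfrac23(b/\lambda)^{3/2}\varepsilon,\tag{3.5}$$

$$t=kx,\qquad \eta=\frac\delta4(1+Q),\qquad s=\frac{\delta k}4Q_1,\qquad \kappa=\frac{\delta k^2}4Q_2 .$$

For fixed $\varepsilon\ne0$, the speed $c=2+\delta$ is a strictly monotone function of $\lambda$. On bounded sets of $(Q,Q_1,Q_2)$, Lemma 4 gives

$$F=3\delta\eta-6\eta^2-bs+O(\varepsilon^3)=\tfrac38\delta^2\,(1-Q^2-\lambda Q_1)+O(\varepsilon^3).$$

Since $4\sigma/(\delta k^3)=8/(3\delta^2)$, system (3.1) becomes

$$Q'=Q_1,\qquad Q_1'=Q_2+O(\varepsilon^4),\qquad Q_2'=1-Q^2-\lambda Q_1+O(\varepsilon).\tag{3.6}$$

By Taylor's formula, this vector field is $C^4$ in all variables and parameters, including at $\varepsilon=0$. The point $E_-$ is an equilibrium for all $(\lambda,\varepsilon)$. For small $\varepsilon\ne0$, every orbit in a fixed bounded set gives a traveling wave. We define

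$$c_*=\tfrac23(b/\lambda_*)^{3/2},\qquad \Phi(X)=\frac{c_*}4\Big(1+Q_*\big(\sqrt{b/\lambda_*}\,X\big)\Big).$$

This function solves (3.3).

**Step 2: the return map.** Let $(\lambda,\varepsilon)$ range over a small neighborhood $\mathcal N$ of $(\lambda_*,0)$. Denote the eigenvalues of (3.6) at $E_-$ by $r$ and $-a\pm i\omega$, with $\omega>0$. We may assume that $0<a\le\frac35r$, and that $\omega/r$ varies by less than a factor $\frac54$ on $\mathcal N$.

Straighten the local invariant manifolds of $E_-$. This gives coordinates $(\xi,y)\in\mathbb C\times\mathbb R$, unrelated to the physical ones, in which

$$\xi'=(-a+i\omega)\xi+O\big(|\xi|(|\xi|+|y|)\big),\qquad y'=ry+O\big(|y|(|\xi|+|y|)\big).$$

We orient $y$ so that $Q_*$ leaves along $y>0$.

In a small box $|\xi|,|y|\le\rho<1$, the quantity $|\xi|$ decays and $|y|$ grows exponentially. Hence $\int(|\xi|+|y|)\,dt=O(\rho)$ along any orbit segment in the box. An orbit entering at $(\rho e^{i\varphi},\rho e^{-r\tau})$, $\tau>0$, therefore reaches $y=\rho$ after time $\tau+O(\rho)$, at the point

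$$\xi=\rho\exp\big(i\varphi+(-a+i\omega)\tau+O(\rho)\big).\tag{3.7}$$

Fix $\rho$ so that the error term in (3.7) has modulus at most $1/20$. Translate $Q_*$ so that it leaves the box at $t=0$.

Following the loop defines a local diffeomorphism from a neighborhood of $\xi=0$ in $\{y=\rho\}$ to the cylinder $\{|\xi|=\rho\}$. It is $C^1$ jointly with the parameters. As $(\xi,\lambda,\varepsilon)\to(0,\lambda_*,0)$ it has the form

$$\varphi=\varphi_*+o(1),\qquad y=d(\lambda,\varepsilon)+\operatorname{Re}(A\xi)+o(|\xi|),$$

with $A\in\mathbb C\setminus\{0\}$ and $d$ continuous.

Let $\mathcal P(\varphi,y)=(\hat\varphi,\hat y)$ be the composition of the two maps. After shrinking $\mathcal N$, we have for $|\varphi-\varphi_*|\le\frac1{20}$, $y=\rho e^{-r\tau}$ and all large $\tau$,

$$|\hat\varphi-\varphi_*|<\tfrac1{20},\qquad \big|\hat y-d-A_0e^{-a\tau}\cos(\omega\tau+\varphi_0)\big|\le\tfrac12A_0e^{-a\tau}.\tag{3.8}$$

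Here $A_0=\rho|A|$ and $\varphi_0=\varphi_*+\arg A$. The return time is $\tau+O(1)$, uniformly on $\mathcal N$.

By Proposition 6, $d(\lambda_*\pm l,0)$ have opposite signs for every small $l>0$. For fixed $l$ this persists for small $\varepsilon$. Hence $d(\cdot,\varepsilon)$ has a zero $\lambda_\varepsilon\in(\lambda_*-l,\lambda_*+l)$ which is an endpoint of an interval on which $d>0$. Let $c_\varepsilon$ be the corresponding speed. It satisfies the stated bound if $l$ is small.

**Step 3: prescribed gaps.** We use a degree argument of the type found in [26]. Put $t_j=\sqrt{b/\lambda}\,\ell_j$. Choose intervals $[\tau_j,\tau_j+\pi/\omega]$ containing $t_j$, with $\omega\tau_j+\varphi_0\in\pi\mathbb Z$, and define the rectangles

$$\mathcal R_j=\big\{(\varphi,\rho e^{-r\tau}):\ |\varphi-\varphi_*|\le\tfrac1{20},\ \tau_j\le\tau\le\tau_j+\pi/\omega\big\}.$$

Write $H_j=A_0e^{-a(t_j+\pi/\omega)}$, and suppose that

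$$|d(\lambda,\varepsilon)|\le H_j/8\quad\text{for all }j.\tag{3.9}$$

This holds at $\lambda=\lambda_\varepsilon$. For sequences bounded by $\bar\ell$, it holds on a common neighborhood of $\lambda_\varepsilon$.

By (3.8), $\hat y-d$ has opposite signs on the two horizontal edges of $\mathcal R_j$, and its modulus there is at least $H_j/2$. Since $rt_{j+1}\ge\frac23rt_j$ and $a\le\frac35r$, all heights in $\mathcal R_{j+1}$ lie in $(0,H_j/8)$ when $\ell_0$ is large. So $\mathcal P$ sends one horizontal edge of $\mathcal R_j$ above $\mathcal R_{j+1}$ and the other below it.

Consider the equations

$$\varphi_j-\hat\varphi(\varphi_{j-1},y_{j-1})=0,\qquad \hat y(\varphi_j,y_j)-y_{j+1}=0$$

for points $(\varphi_j,y_j)\in\mathcal R_j$. Whatever the values of the other variables, the first expression has opposite signs at the two extreme values of $\varphi_j$. The second has opposite signs at the two extreme values of $y_j$.

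For a periodic sequence, take the indices modulo the period. The Poincaré–Miranda theorem then gives a periodic orbit. For a general sequence, apply the same theorem to the equations with $|j|\le n$, keeping the points with indices $\pm(n+1)$ fixed in their rectangles. A diagonal subsequence as $n\to\infty$ converges to an orbit of $\mathcal P$ which visits all the $\mathcal R_j$ in order.

Let $\bar t_j$ be the time at which the resulting solution leaves the box to follow the loop towards $\mathcal R_j$. Then $\bar t_{j+1}-\bar t_j=t_j+O(1)$. The points $X_j=\sqrt{\lambda/b}\,\bar t_j$ therefore have the required gaps.

To prove (3.4), fix a large $\bar T$, and let $(\lambda,\varepsilon)\to(\lambda_*,0)$ and $\ell_0\to\infty$. By (3.7) and continuous dependence, $Q(\bar t_j+\cdot)\to Q_*$ on $[-\bar T,\bar T]$, uniformly in $j$. At all remaining times the orbit is in the box, and $|\xi|+|y|$ is exponentially small in $\bar T$. The tails of the sum in (3.4) obey a bound of the same kind. Choosing first $\bar T$, then $l$ and $\ell_0$, and finally $S_0$, we obtain statements 1 and 2.

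**Step 4: entropy.** Take $n$ equally spaced gap values from $\ell$ to $\frac32\ell$, with $\ell$ so large that the corresponding rectangles are disjoint. Every sequence of these values is admissible in statement 2.

The points whose full $\mathcal P$-orbits remain in the union of the rectangles form a compact invariant set. Its itinerary map to the full shift is continuous, and it is onto by Step 3. The rectangles are close to the circle $\{|\xi|=\rho,\ y=0\}$, which the loop meets only once, so $\mathcal P$ is the first return map to this set. The return times are bounded, and hence the flow through the set has positive entropy.

A point $(\eta,s,\kappa)$ determines a wave profile continuously, and it is determined by the values of $\eta,\eta',\eta''$ at $x=0$. This proves statement 3.

**Step 5: finitely many humps.** This step uses the familiar generation of secondary loops at a saddle-focus; compare [7]. Fix $\varepsilon$. Let $d_n(\lambda)$ be the height of the $n$th return of the unstable branch, defined when the earlier heights are small and positive. Thus $d_1=d$.

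For small $y_0>0$, choose a compact interval $\mathcal I_1$ with endpoint $\lambda_\varepsilon$ which $d$ maps onto $[0,y_0]$. We choose it on the side where $d>0$, so that it shrinks to $\lambda_\varepsilon$ as $y_0\to0$.

Suppose that $d_n$ maps an interval $\mathcal I_n\subset\mathcal I_1$ continuously onto $[0,y_0]$. Pass to a subinterval which is mapped onto $[y_0^{3/2},y_0]$. On it, $\tau=r^{-1}\log(\rho/d_n)$ satisfies $e^{-a\tau}\ge y_0^{9/10}$. Since $\omega/r$ varies by less than a factor $\frac54$, the phase $\omega\tau$ varies by more than $2\pi$ if $y_0$ is small.

By (3.8), $d_{n+1}$ therefore takes a value at least $\frac12A_0y_0^{9/10}>y_0$ and a value at most $y_0-\frac12A_0y_0^{9/10}<0$. So it maps some further subinterval $\mathcal I_{n+1}$ onto $[0,y_0]$.

A zero of $d_n$ in $\mathcal I_n$ gives a homoclinic orbit with $n$ circuits, and (3.4) follows as in Step 3. For $n\ge2$ we have $y_0^{3/2}\le d\le y_0$ on $\mathcal I_n$. Letting $y_0\to0$ produces infinitely many distinct speeds converging to $c_\varepsilon$. ∎

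### 3.3 Subcritical Reynolds numbers

**Theorem 7.** *Let $0\le R<R_c$. There is $\vartheta>0$ such that every traveling wave with*

$$S>1/\vartheta,\qquad |c-2|+\|\eta\|_{C^2}+\|(u-U,v)\|_{C^2}<\vartheta$$

*is either independent of $x$, or converges to two different uniform films as $x\to\pm\infty$.*

*Proof.* Equation (1.2) bounds the mean-free part of the pressure, and (2.6) then bounds $q$. Thus $w$ stays close to $w_*$ in $\mathcal Z$, and it lies on the center manifold. Define

$$\mathcal H=Ss\kappa-\int_0^\eta F(\eta_1,0,0,\mu)\,d\eta_1 .$$

Since $\partial_sF(0)=-b>0$, system (3.1) gives

$$\mathcal H'=S\kappa^2(1+s^2)^{3/2}+s\big(F(\eta,s,\kappa,\mu)-F(\eta,0,0,\mu)\big)\ge S\kappa^2+\tfrac12|b|s^2-C|s||\kappa| .$$

For large $S$ the right side is positive definite in $(s,\kappa)$. Hence both limit sets of the orbit consist of equilibria.

For $\sigma>0$ an equilibrium is a uniform film $u=2hy-y^2$. By (1.6) it satisfies $\eta(3\delta-6\eta-2\eta^2)=0$, so there are at most two near the origin. Each limit set is connected and is therefore a single equilibrium. If the two coincide, then $\mathcal H$ is constant along the orbit, and so is the orbit itself. ∎

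## Appendix A. Splitting of the explicit connection

Equation (1.7) is invariant under $Q(t)\mapsto-Q(-t)$. Let

$$\beta^3=\frac{11}{120},\qquad \lambda_0=\frac{19}{30\beta},\qquad T=\tanh\beta t .$$

For $\lambda=\lambda_0$, the function $Q_0=\frac12(11T^3-9T)$ solves (1.7). This is the solution of Kuramoto and Tsuzuki [13]. It runs from $E_-$ to $E_+$ along their one-dimensional invariant manifolds, and $Q_0'(0)\ne0$. At $\lambda_0$ we have

$$r=2\beta,\qquad r^2=\tfrac{11}{19}\lambda_0>\tfrac12\lambda_0,\qquad \lambda_0^{3/2}=\sqrt{\tfrac{6859}{2475}}<\tfrac53<\tfrac{13\pi}{24}.\tag{A.1}$$

For $\lambda$ near $\lambda_0$, let $Q^\lambda$ be the continuation of $Q_0|_{(-\infty,0]}$ in the unstable manifold of $E_-$, normalized by $Q^\lambda(0)=0$.

**Lemma 8.** *The derivative $\partial_\lambda(Q^\lambda)''(0)$ is nonzero at $\lambda_0$.*

*Proof.* Let $\mathcal Lf=f'''+\lambda_0f'+2Q_0f$. If $\chi'''+\lambda_0\chi'-2Q_0\chi=0$, then

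$$[\chi,f]:=\chi f''-\chi'f'+(\chi''+\lambda_0\chi)f\qquad\text{satisfies}\qquad[\chi,f]'=\chi\,\mathcal Lf .$$

Choose the solution $\chi$ with $\chi(0)=1$, $\chi'(0)=0$ and $[\chi,Q_0']=0$. This is possible because $Q_0'(0)\ne0$ and $\mathcal LQ_0'=0$. The function $\chi$ is even.

At $+\infty$ the equation for $\chi$ is an exponentially small perturbation of one with exponents $r$ and $-r/2\pm i\omega$. The function $Q_0'$ is asymptotic to a nonzero multiple of $e^{-rt}$, and $[e^{rt},e^{-rt}]=3r^2+\lambda_0\ne0$. So $\chi$ has no growing component and decays exponentially. In particular, $\int_{\mathbb R}\chi\,\mathcal Lf=0$ whenever $f$ and its derivatives grow at most polynomially.

The function $f=\partial_\lambda Q^\lambda|_{\lambda_0}$ satisfies $\mathcal Lf=-Q_0'$ and $f(0)=0$, and it decays at $-\infty$. Therefore

$$f''(0)=[\chi,f](0)=-\tfrac12\int_{\mathbb R}\chi Q_0'\,dt.$$

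Suppose that this integral vanishes. The identities

$$\mathcal L(tQ_0')=3Q_0'''+\lambda_0Q_0',\qquad Q_0'''+\lambda_0Q_0'=1-Q_0^2,\qquad \mathcal LQ_0=1+Q_0^2$$

show in turn that $\chi$ is orthogonal to $Q_0'''$, to $1-Q_0^2$ and to $1$. The three functions

$$1,\qquad \tfrac2\beta Q_0'=-9+42T^2-33T^4,\qquad 120\,\mathcal LT=54-1068T^2+1254T^4$$

span the even polynomials in $T$ of degree at most four.

For odd $j$, $120\,\mathcal LT^j$ is an even polynomial with leading term $11\big(120-j(j+1)(j+2)\big)T^{j+3}$, which is nonzero. By induction, $\chi$ is orthogonal to all even polynomials in $T$. By parity it is orthogonal to the odd ones too. Weierstrass' theorem gives $\chi=0$, a contradiction. ∎

## Appendix B. Topological transversality

Throughout this appendix $\lambda=\lambda_0$. The existence of a topologically transverse orbit from $E_+$ to $E_-$ at this value is due to Ibáñez and Rodríguez [8]. We include a proof of the precise form that we use.

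With $Y=Q-1$, solutions of (1.7) satisfy the following identities, of which the first two are standard for this equation:

$$\begin{aligned}
I_1&=\tfrac12Q''^2+\tfrac\lambda2Q'^2+(Q^2-1)Q', & I_1'&=2QQ'^2,\\
I_2&=Q'Q''+\tfrac13Q^3-Q, & I_2'&=Q''^2-\lambda Q'^2,\\
I_3&=YY''-\tfrac12Y'^2+\tfrac\lambda2Y^2, & I_3'&=-(1+Q)Y^2,\\
I_4&=Y''-rY'+(\lambda+r^2)Y, & I_4'&=-rI_4-Y^2 .
\end{aligned}$$

**Lemma 9.** *Let $Q$ be a nonconstant solution in the unstable manifold of $E_+$. Then $Q$ has a first zero, and $(Q',Q'')\ne(0,0)$ up to and including that zero. If $Q'=0$ there, then $Q''>0$ there, and $Q$ has a second zero, at which $Q'<0$ and $Q''<0$.*

*Proof.* **(i)** We first show that a solution with $Q>0$ and $I_1>0$ at some time must vanish later. Suppose not. Since $(Q''+\lambda Q)'\le1$ and $Q>0$, the solution is bounded on bounded intervals and exists for all later times.

Test (1.7) against translates of $\phi=\phi_0^6$, where $\phi_0\ge0$ is a smooth bump function. As $|\phi'''+\lambda\phi'|\le C\phi^{1/2}$, we get

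$$\int\phi Q^2\le C+C\Big(\int\phi Q^2\Big)^{1/2}.$$

So $\int_t^{t+1}Q^2$ is bounded. Variation of constants on unit intervals then shows that $(Q,Q',Q'')$ is bounded. On the forward limit set, $I_1$ is a positive constant. This forces $QQ'=0$, so the limit set consists of equilibria. But $I_1=0$ at the equilibria, a contradiction.

For the solution in the lemma, $I_1$ increases from $0$ while $Q>0$. This proves the first assertion.

**(ii)** Suppose that the first zero is at $t=0$ and that $Q'(0)=0$. Put $K_0=Q''(0)$. The identities for $I_4$ and $I_3$ give

$$\lambda+r^2-K_0=\int_{-\infty}^0e^{rt}Y^2\,dt<\int_{-\infty}^0(1+Q)Y^2\,dt=K_0-\tfrac\lambda2 .$$

By (A.1), $K_0>\frac34\lambda+\frac12r^2>\lambda$.

**(iii)** By (i), $Q$ returns to zero, so it has a first critical point $t_1>0$. Write $Q(t_1)=m$ and $Q''(t_1)=-K_1$. Since $I_1>0$, we have $K_1>0$. We claim that

$$m\ge\sqrt3,\qquad K_1>\lambda m.\tag{B.1}$$

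On $[0,t_1]$, regard $Z=\frac12Q'^2$ as a function of $Q$. Then

$$Z(0)=Z(m)=0,\qquad Z_Q(0)=K_0,\qquad Z_{QQ}=-\lambda+\frac{1-Q^2}{Q'} .$$

Hence $Z\ge\frac\lambda2Q(2-Q)$ as long as $Q\le1$, and so $m>1$.

Let $m_0=\max\{0,(m-2)/(m-1)\}\in[0,1)$. The affine function $Q(2-Q)-(Q-m_0)(m-Q)$ is nonnegative at $Q=m_0$ and at $Q=1$. Thus $Z-\frac\lambda2(Q-m_0)(m-Q)$ is nonnegative on $[m_0,1]$. It is also concave on $[1,m]$ and vanishes at $m$. Consequently

$$Q'\ge\sqrt{\lambda(Q-m_0)(m-Q)}\qquad\text{for }m_0\le Q\le m.\tag{B.2}$$

If $m\le2$, then $m_0=0$ and (B.2) gives $t_1\le\pi/\sqrt\lambda$. Wirtinger's inequality for $Q'$ then yields

$$\tfrac13m^3-m=I_2(t_1)-I_2(0)=\int_0^{t_1}(Q''^2-\lambda Q'^2)\,dt\ge0.$$

So $m\ge\sqrt3$ in all cases.

The identity for $I_1$ and (B.2) give

$$K_1^2=K_0^2+4\int_0^mQ\,Q'\,dQ\ge\lambda^2+\frac{\pi\sqrt\lambda}4(m^2-m_0^2)(m-m_0).$$

We check that $(m^2-m_0^2)(m-m_0)\ge\frac{13}6(m^2-1)$.

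- For $m\le2$, this follows from $m^3\ge\frac{3\sqrt3}2(m^2-1)$.
- For $2\le m\le\frac52$, we have $m_0\le\frac13$ and $m-m_0=(m-1)+(m-1)^{-1}\ge2$, while $2(m^2-\frac19)\ge\frac{13}6(m^2-1)$.
- For $m\ge\frac52$, we have $m-m_0\ge\frac{13}6$ and $m_0<1$.

By (A.1), $\frac{13\pi}{24}\sqrt\lambda>\lambda^2$. Hence $K_1^2>\lambda^2m^2$, and (B.1) is proved.

**(iv)** Let $t>t_1$ be such that $Q''<0$ on $[t_1,t)$ and $Q(t)\ge0$. By concavity,

$$\int_{t_1}^tQ^2\ge\tfrac13m^2(t-t_1)\ge t-t_1.$$

Integrating (1.7), we obtain

$$Q''(t)\le Q''(t)+\lambda Q(t)=-K_1+\lambda m+\int_{t_1}^t(1-Q^2)<0 .$$

So $Q''$ stays negative up to and including the next zero of $Q$, and $Q'<0$ there. ∎

**Lemma 10.** *In the half-plane $\Sigma=\{Q=0,\ Q'<0\}$, the unstable manifold of $E_+$ contains an analytic arc $Q''=g(Q')$ on which $g$ changes sign. The stable manifold of $E_-$ contains the arc $Q''=-g(Q')$.*

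*Proof.* Label the nonconstant orbits in the unstable manifold by the points $\alpha$ of a small analytic circle around $E_+$ in that manifold, transverse to the flow. Call $\alpha$ *grazing* if $Q'=0$ at the first zero of $Q$.

Grazing orbits exist. The tangent plane $\{I_4=0\}$ of the unstable manifold projects isomorphically onto the $(Q',Q'')$-plane, so $(Q',Q'')$ winds once around the origin along the circle. If no orbit were grazing, the time of the first zero would be continuous in $\alpha$. By Lemma 9, the flow would then deform this loop into the half-plane $Q'<0$ without meeting the origin, which is impossible.

Next, let $f$ be a nontrivial linear combination of $\partial_\alpha Q$ and $Q'$. It solves the linearized equation and decays at $-\infty$, and

$$\big(ff''-\tfrac12f'^2+\tfrac\lambda2f^2\big)'=-2Qf^2 .$$

The expression in parentheses is therefore negative at the first zero of $Q$, so $(f,f')\ne(0,0)$ there. In other words,

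$$Q''\,\partial_\alpha Q-Q'\,\partial_\alpha Q'\ne0\quad\text{at the first zero.}\tag{B.3}$$

The non-grazing set is open, and on it the first intersection with $\Sigma$ is analytic in $\alpha$. The $\alpha$-derivative of its coordinate $Q'$ is $\partial_\alpha Q'-Q''\partial_\alpha Q/Q'$, which is nonzero by (B.3).

Near a grazing orbit, the solutions have a nondegenerate local minimum close to the point of grazing. By (B.3), the value of this minimum has nonzero derivative in $\alpha$. There are thus two types of one-sided behavior as $\alpha$ approaches the grazing value.

- On the side where the minimum is negative, $(Q',Q'')$ at the first zero tends to $(0,K_0)$, with $K_0>0$.
- On the other side, by Lemma 9, it tends to a point with $Q'<0$ and $Q''<0$.

In particular, the grazing values are isolated, and hence finite in number.

Take an arc between consecutive grazing values with one end of the first type. Along it, $Q'$ at the first zero is negative and strictly monotone, so it cannot tend to zero at both ends. The other end is therefore of the second type. The image of this arc in $\Sigma$ is an analytic graph $Q''=g(Q')$ on which $g$ takes both signs. The last assertion follows from the symmetry $Q(t)\mapsto-Q(-t)$. ∎

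## Appendix C. Proof of Proposition 6

Choose a short compact piece of the arc in Lemma 10 with $g$ of opposite signs at its ends. For $\lambda$ near $\lambda_0$, the corresponding piece of the stable manifold of $E_-$ persists as a graph $Q''=-g_\lambda(Q')$ over a slightly larger interval. The function $g_\lambda$ is analytic in both variables, and $g_{\lambda_0}=g$.

Near $E_+$, use straightening coordinates $(\xi,y)$ as in Step 2 of Section 3.2, with the roles of stable and unstable directions exchanged. At $\lambda_0$, the chosen piece of the arc corresponds under the flow to an interval $\varphi_1\le\arg\xi\le\varphi_2$ on the circle $\{|\xi|=\rho,\ y=0\}$.

The unstable branch $Q^\lambda(t)$ of $E_-$ and the stable branch $-Q^\lambda(-t)$ of $E_+$ meet $\Sigma$ at the points

$$\big(0,\ (Q^\lambda)'(0),\ \pm(Q^\lambda)''(0)\big).$$

By Lemma 8, these points separate at a nonzero rate as $\lambda$ leaves $\lambda_0$. The unstable branch therefore enters the box around $E_+$ with

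$$\xi=C_1(\lambda-\lambda_0)+O\big((\lambda-\lambda_0)^2\big),\qquad C_1\ne0.$$

For $\lambda>\lambda_0$ it leaves through $|\xi|=\rho$ after a time $\tau(\lambda)$, which tends to infinity as $\lambda\downarrow\lambda_0$. At the exit point $y\to0$. The estimate leading to (3.7) shows that a continuous choice of the exit angle satisfies

$$\arg\xi=\omega\tau(\lambda)+O(1)\to\infty .$$

Hence there are intervals $[\lambda',\lambda'']$, arbitrarily close to $\lambda_0$, which the exit angle maps onto a $2\pi\mathbb Z$-translate of $[\varphi_1,\varphi_2]$, endpoints to endpoints. For $\lambda$ in such an interval, the orbit goes on to cross $\Sigma$ transversally near the chosen piece of the arc. At this crossing put

$$D(\lambda)=Q''+g_\lambda(Q').$$

The function $D$ is analytic. If the interval is close enough to $\lambda_0$, its values at $\lambda'$ and $\lambda''$ are close to the values of $2g$ at the two ends of the piece, so they have opposite signs. Thus $D$ has an isolated zero $\lambda_*$ at which it changes sign. At $\lambda_*$ the orbit is homoclinic to $E_-$.

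Finally, the flow from $\Sigma$ to a cross-section near $E_-$ is a local diffeomorphism. It takes the curve $Q''=-g_\lambda(Q')$ to the local stable manifold, and the two sides of the curve to the two sides of that manifold. The sign change of $D$ is therefore the sign change asserted in Proposition 6. ∎

## References

[1] D. Abraham and M. H. Wheeler. Global bifurcation for steady viscous roll waves on an incline. arXiv:2607.21142.

[2] P. G. Barrientos, S. Ibáñez and J. A. Rodríguez. Heteroclinic cycles arising in generic unfoldings of nilpotent singularities. arXiv:1507.06249.

[3] T. B. Benjamin. Wave formation in laminar flow down an inclined plane. *J. Fluid Mech.* 2, 1957.

[4] D. J. Benney. Long waves on liquid films. *J. Math. and Phys.* 45, 1966.

[5] B. Buffoni, M. D. Groves and J. F. Toland. A plethora of solitary gravity-capillary water waves with nearly critical Bond and Froude numbers. *Philos. Trans. R. Soc. London A* 354, 1996.

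[6] H.-C. Chang. Wave evolution on a falling film. *Annu. Rev. Fluid Mech.* 26, 1994.

[7] J. W. Evans, N. Fenichel and J. A. Feroe. Double impulse solutions in nerve axon equations. *SIAM J. Appl. Math.* 42, 1982.

[8] S. Ibáñez and J. A. Rodríguez. Shil'nikov configurations in any generic unfolding of the codimension-three nilpotent singularity on $\mathbb R^3$. *J. Differential Equations* 208, 2005.

[9] G. Iooss, A. Mielke and Y. Demay. Theory of steady Ginzburg–Landau equation in hydrodynamic stability problems. *Eur. J. Mech. B Fluids* 8, 1989.

[10] D. D. Joseph. Eigenvalue bounds for the Orr–Sommerfeld equation. *J. Fluid Mech.* 33, 1968.

[11] P. L. Kapitza and S. P. Kapitza. Wave flow of thin layers of a viscous fluid III. *Zh. Eksp. Teor. Fiz.* 19, 1949.

[12] K. Kirchgässner. Wave-solutions of reversible systems and applications. *J. Differential Equations* 45, 1982.

[13] Y. Kuramoto and T. Tsuzuki. Persistent propagation of concentration waves in dissipative media far from thermal equilibrium. *Prog. Theor. Phys.* 55, 1976.

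[14] G. Leoni and I. Tice. Traveling wave solutions to the free boundary incompressible Navier–Stokes equations. *Comm. Pure Appl. Math.* 76, 2023.

[15] D. Michelson. Steady solutions of the Kuramoto–Sivashinsky equation. *Physica D* 19, 1986.

[16] A. Mielke. Reduction of quasilinear elliptic equations in cylindrical domains with applications. *Math. Methods Appl. Sci.* 10, 1988.

[17] A. A. Nepomnyashchii. Stability of wave regimes in a film flowing down an inclined plane. *Izv. Akad. Nauk SSSR, Mekh. Zhidk. Gaza*, no. 3, 1974.

[18] D. Nilsson. Internal gravity-capillary solitary waves in finite depth. arXiv:1512.05936.

[19] T. Nishida, Y. Teramoto and H. Yoshihara. Hopf bifurcation in viscous incompressible flow down an inclined plane. *J. Math. Fluid Mech.* 7, 2005.

[20] A. Pumir, P. Manneville and Y. Pomeau. On solitary waves running down an inclined plane. *J. Fluid Mech.* 135, 1983.

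[21] L. P. Shilnikov. A case of the existence of a denumerable set of periodic motions. *Soviet Math. Dokl.* 6, 1965.

[22] G. I. Sivashinsky and D. M. Michelson. On irregular wavy flow of a liquid film down a vertical plane. *Prog. Theor. Phys.* 63, 1980.

[23] N. Stevenson and I. Tice. Gravity driven traveling bore wave solutions to the free boundary incompressible Navier–Stokes equations. arXiv:2505.24562.

[24] D. Wilczak. The existence of Shilnikov homoclinic orbits in the Michelson system: a computer assisted proof. *Found. Comput. Math.* 6, 2006.

[25] C.-S. Yih. Stability of liquid flow down an inclined plane. *Phys. Fluids* 6, 1963.

[26] P. Zgliczyński and M. Gidea. Covering relations for multidimensional dynamical systems. *J. Differential Equations* 202, 2004.

[27] *The Navier–Stokes equations are chaotic.* Preprint, arXiv:2612.09214.
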